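# The folk theorem under noisy local monitoring

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider discounted repeated games with at least three players, in which each player receives noisy private signals about a few neighbours, and possibly no information about anyone else. There is no cheap talk, no mediator and no public randomisation. We prove that if the monitoring graph is 2-connected, then every interior feasible and individually rational payoff vector is an exact sequential-equilibrium payoff for patient players. The noise is independent across observed players, and may be arbitrarily strong as long as the actions of neighbours are statistically identifiable. For undirected networks with independent links, 2-connectivity is also necessary, even for Nash equilibria. The proof combines a fault-tolerant agreement protocol, run through the actions themselves, with transfers that make obedience optimal whatever a player believes about the past.

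## 1. Introduction

Repeated games are the standard model of long-term interaction between selfish agents. Their central result is the folk theorem: under a dimension condition, patient players who observe all actions can sustain any feasible payoff vector above their minmax values [FM86]. Its proof relies on everybody seeing who has deviated.

In a large system this fails in two ways. Monitoring is *local*, since an agent only watches her neighbours. It is also *noisy and private*, since she makes mistakes and does not know what the others have seen. Each obstacle has a large literature. When both are present and there is no communication, Fudenberg and Levine obtained a partial folk theorem for approximate equilibria [FL91]. To our knowledge, the exact folk theorem for discounted games has remained open in this setting, even on a ring with symmetric binary noise.

The two obstacles reinforce each other. News of a deviation must be relayed by costly actions, through players who may wish to distort it. A relay can act ambiguously, so that her neighbours read different messages. Moreover, a player who reads an unexpected message may blame the noise and prefer to ignore it.

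### Our contributions

We settle the question when the signals about a player depend only on her own action and are independent of the signals about the others. Draw an arc from $k$ to $j$ when the signal of $j$ statistically identifies the action of $k$.

- If this directed graph is 2-connected, the folk theorem holds in sequential equilibrium for all payoff functions, with respect to the mixed minmax values (Theorem 5.1).
- For undirected networks with independent links, 2-connectivity is necessary (Theorem 6.1). On connected networks, it is necessary even if payoffs only depend on neighbours.

Table 1 compares this with earlier results.

| | Who is observed | Noise | Messages | Equilibrium |
|---|---|---|---|---|
| [FL91] | connected structure | arbitrary | none | approximate, part of the payoff set |
| [RT98] | neighbours | none | none | Nash, undiscounted |
| [Ben25] | neighbours | none | local | perfect Bayesian |
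| [HO06] | everybody | vanishing | none | sequential |
| [Sug22] | the only opponent | generic | none | sequential |
| Theorem 5.1 | neighbours | arbitrary level | none | sequential |

*Table 1. Folk theorems under private monitoring.*

Section 3 reduces the problem to a finite game with transfers. Section 4 builds a protocol for that game which withstands one arbitrary player, including her ambiguous messages. Section 5 makes the protocol exactly optimal, using two devices. First, each player follows slightly randomised instructions from two neighbours, and her penalty for disobeying is divided by the probability of these instructions. This removes her beliefs about the past from her decision problem. Second, players choose frequencies of actions and play them in random order. Mixed punishments then require indifference between finitely many frequencies only.

### Example

Consider farms around a lake, each deciding daily whether to discharge waste. The damage is shared by all, but is not observed. Each farmer only watches the two adjacent farms, and each observation is independently wrong with probability $0.49$. By Theorem 5.1, patient farmers can sustain any interior feasible and individually rational payoff. If the farms lie along a river, so that the graph is a path, this fails for some payoff functions, however small the positive error probability.

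### Related work

With public communication, folk theorems under private monitoring are proved in [BK96, Com98, KM98]. Without it, Matsushima [Mat04] and Yamamoto [Yam12] use review strategies under conditionally independent signals, and obtain folk theorems for prisoner's dilemmas. Hörner and Olszewski [HO06] handle general games with almost-perfect monitoring, and Sugaya [Sug22] handles generic two-player monitoring. Working-paper versions of [Sug22] allow more players. To our knowledge, they require each player to be informed about each of the others.

Connectivity conditions appear in [FL91]. For noiseless observation of neighbours, 2-connectivity was identified by Renault and Tomala [RT98]; see [Tom11, Lac12, NP14] for related models. Benso [Ben25] obtains sequential rationality using local cheap talk, building on [LRV24].

We use several known ideas.

- Letting one opponent control a player's continuation payoff through a binary state comes from [HO06].
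- Communicating through actions, with rare random messages, is used in [Sug22], and payments attached to rare recommendations in [Rah12].
- Reasoning on each player who may be suspected of a unilateral deviation is the method of [Tom98, BBMU15].
- Our agreement routine adapts the local-broadcast algorithm of Khan, Naqvi and Vaidya [KNV19], adding grades in the spirit of [FM97].

Apart from Menger's theorem and Hoeffding's inequality, we prove what we need.

## 2. Definitions

### 2.1. Repeated games with private signals

For a finite set $X$, we view the set $\Delta(X)$ of distributions as a subset of $\mathbb R^X$, and identify elements of $X$ with unit vectors. We write $\|\cdot\|$ for the $\ell^1$-norm.

**Definition 2.1.** A *game with private signals* consists of:

- a set $I=\{1,\dots,n\}$ of players, with $n\ge3$;
- finite action sets $A_i$, each containing two distinguished actions $0$ and $1$;
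- payoff functions $u_i\colon A\to\mathbb R$, where $A=\prod_iA_i$;
- for each player $k$, finite sets $(Y_{kj})_{j\ne k}$ and distributions $q_k(\cdot\mid a_k)$ on $\prod_{j\ne k}Y_{kj}$, whose marginals $q_{kj}(\cdot\mid a_k)$ have full support.

In each period $t$, the players choose a profile $a^t$. Then, independently for each $k$, the signals $(y^t_{kj})_{j\neq k}$ about $k$ are drawn from $q_k(\cdot\mid a^t_k)$. Player $j$ observes only her own action and the signals $(y^t_{kj})_{k\ne j}$. A singleton $Y_{kj}$ means that $j$ sees nothing of $k$. Signals about the same player may be correlated.

Players randomise privately. With discount factor $\delta\in(0,1)$, player $i$ receives $(1-\delta)\,\mathbb E\sum_{t\ge1}\delta^{t-1}u_i(a^t)$. In Sections 3 to 5 we rescale so that $|u_i|\le1$. We extend $u_i$ multilinearly to $\prod_j\mathbb R^{A_j}$, so that $|u_i(p)|\le\prod_j\|p_j\|$.

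### 2.2. Equilibria

The *minmax value* of $i$ is $\underline v_i=\min_{\alpha_{-i}}\max_{a_i}u_i(a_i,\alpha_{-i})$, where $\alpha_{-i}$ ranges over $\prod_{j\ne i}\Delta(A_j)$. We set
$$V^*=\{v\in\operatorname{conv}u(A)\mid v_i\ge\underline v_i\text{ for all }i\}.$$
We say that *the folk theorem holds* if every compact subset of the interior of $V^*$ consists of sequential-equilibrium payoffs for all $\delta$ close enough to $1$. The next fact is standard [Sek97].

**Lemma 2.2.** *Every Nash-equilibrium payoff is a sequential-equilibrium payoff.*

*Proof.* Let $\sigma$ be a Nash equilibrium. By full support, each private history of $i$ has positive probability when she plays the actions recorded in it against $\sigma_{-i}$. Bayes' rule thus determines her consistent beliefs everywhere, and these exclude deviations by others. The strategy $\sigma_i$ is optimal at the histories that it reaches. At the other histories, replace it with an optimal continuation. This changes neither the outcome nor the decision problem of any other player. ∎

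### 2.3. The monitoring graph

**Definition 2.3.** The *monitoring graph* $G$ has vertex set $I$. It has an arc $k\to j$ when the vectors $q_{kj}(\cdot\mid a)$, for $a\in A_k$, are linearly independent. We then call $j$ an *observer* of $k$. The graph is *2-connected* if $G-m$ is strongly connected for every vertex $m$.

## 3. Preliminary results

From here to the end of Section 5, we assume that $G$ is 2-connected. All paths are simple and directed.

### 3.1. Disjoint paths

**Lemma 3.1.** *Every vertex has an out-neighbour and two in-neighbours. For distinct $k,m,j$, there are paths from $k$ to $j$ and from $m$ to $j$ that share only $j$.*

*Proof.* For any $m\ne j$, the graph $G-m$ is strongly connected and has at least two vertices. Hence $j$ has an in-neighbour and an out-neighbour other than $m$, which gives the first claim. For the second, add a source with arcs to $k$ and $m$. No single vertex separates it from $j$, so Menger's theorem applies. ∎

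For each player $i$ we fix an observer $c(i)$, her *controller*, and two distinct in-neighbours, her *instructors*.

### 3.2. Unbiased estimators

For each arc $k\to j$, linear independence gives a map $\varphi_{kj}\colon Y_{kj}\to\mathbb R^{A_k}$ such that $\sum_yq_{kj}(y\mid a)\varphi_{kj}(y)=a$ for all $a\in A_k$. Let $\Phi\ge1$ bound all the norms $\|\varphi_{kj}(y)\|$. We abbreviate $\varphi_{i\,c(i)}(y^t_{i\,c(i)})$ as $\varphi_i^t$.

A *slot* $z$ is an interval of periods. The *frequency* of $k$ in $z$, and its *estimate* by an observer $j$, are
$$p_k=\frac1{|z|}\sum_{t\in z}a^t_k,\qquad \hat p_{kj}=\frac1{|z|}\sum_{t\in z}\varphi_{kj}(y_{kj}^t).$$

**Lemma 3.2.** *Let $k$ play a fixed sequence of actions in a slot $z$.*

1. *The joint law of the estimates $(\hat p_{kj})_j$ depends only on $p_k$ and $|z|$. For fixed $\tau>0$, the probability that $\|\hat p_{kj}-p_k\|>\tau$ is exponentially small in $|z|$, uniformly in $p_k$.*
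2. *For every polynomial $P$ on $\mathbb R^{A_k}$, there is a function $\hat P$ of $(\varphi_k^t)_{t\in z}$, bounded independently of $|z|$, such that $\mathbb E\hat P=P(p_k)$ for every sequence of actions.*

*Proof.* The first item follows from symmetry and Hoeffding's inequality. For the second, a monomial in $p_k$ is an average of products of indicators $\mathbf 1[a_k^t=a]$. Each such product is either identically zero or a product over distinct periods. In the latter case, replace each $\mathbf 1[a_k^t=a]$ with the coordinate $\varphi_k^t(a)$. Independence across periods gives the expectation. ∎

### 3.3. Reduction to a finite game with transfers

A *state* is a vector $x\in\{-1,+1\}^I$. The *sign* $x_i$ is known to $c(i)$, and indicates whether $i$ is to receive a low or a high payoff. A *block* is the undiscounted game of $L$ periods. The *record* of player $j$ consists of the signs she knows and her private history in the block.

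**Definition 3.3.** Let $v\in\mathbb R^I$ and $\varepsilon>0$. A *block scheme* for $(v,\varepsilon)$ consists of a length $L$, block strategy profiles $\sigma^x$, and real-valued transfers $\pi_i$. The strategy $\sigma_j^x$ depends only on the signs known to $j$, and $\pi_i$ is a function of the records of the players other than $i$. We require, for all $i$ and $x$:

- **(B1)** against $\sigma^x_{-i}$, every strategy of $i$ satisfies
$$\mathbb E\Big[\sum_{t=1}^Lu_i(a^t)+\pi_i\Big]\le L(v_i+\varepsilon x_i),$$
with equality for $\sigma_i^x$;
- **(B2)** $x_i\pi_i\le-1$ for all records.

**Proposition 3.4.** *If there is a block scheme for $(v,\varepsilon)$, then for all $\delta$ close enough to $1$, every $w\in v+[-\varepsilon,\varepsilon]^I$ is a Nash-equilibrium payoff.*

*Proof.* We first take an integer $N$ large, and then $\delta$ close to $1$. Time is divided into *epochs*. An epoch has a fixed state $x$. It consists of $N$ blocks, in each of which $\sigma^x$ is played afresh, followed by a report phase. Periods are numbered from the start of the epoch.

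*The report phase.* For each $i$ and each $j\notin\{i,c(i)\}$, player $j$ draws a uniform index $\nu\in\{1,\dots,N\}$. She encodes $\nu$ and her record of block $\nu$ as a string of fixed length $O(\log N)$. This string is forwarded to $c(i)$ along a fixed path of $G-i$, according to a fixed schedule.

To send a bit $b$ over an arc, the speaker draws a fresh uniform bit $b'$. She plays $b'$ for $K'$ periods, then $b\oplus b'$ for $K'$ periods, while everybody else plays $0$. The receiver reads each half by comparing the coordinate $1$ of her estimate with $1/2$. Thus, in any given period, the speaker's action is uniform on $\{0,1\}$, whatever the message.

By Lemma 3.2, some $K'=O(\log N)$ ensures that all strings meant for the controller of $i$ arrive intact with probability at least $1-N^{-n}$. The epoch then has length $S=NL+O(\log^2N)$.

*Estimating the transfers.* Fix $i$ and the records of $c(i)$. For a tuple $\mathbf m$ of $n-2$ strings, set $F(\mathbf m)=0$ unless all strings are well formed and carry the same index $\nu$. In that case set
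$$F(\mathbf m)=N^{n-2}\Big(\pi_i+x_i+\sum_{t\in\text{block }\nu}(1-\delta^{t-1})\,u_i(\varphi_i^t,a^t_{-i})\Big),$$
evaluated on the records in $\mathbf m$ and on the record of $c(i)$ for block $\nu$. Averaging over the indices gives the sum of the bracket over all blocks. For $\delta$ close to $1$ we have $\|F\|_\infty=O(N^{n-2})$, and (B2) gives $x_iF\le1$.

Let $W(\mathbf m,\mathbf m')$ be the probability of receiving $\mathbf m'$ when $\mathbf m$ is sent. The paths avoid $i$, so $W$ does not depend on her behaviour. Since $\|W-\mathrm{Id}\|_{\infty}\le2N^{-n}$, the function $\hat F=W^{-1}F$ exists, and $\|\hat F-F\|_\infty\le4N^{-n}\|F\|_\infty\le1$ for large $N$. Given the tuple $\mathbf m$ that is sent, $\hat F(\mathbf m')$ has expectation exactly $F(\mathbf m)$.

*Cancelling the payoffs of the report phase.* For a period $t$ of that phase, set $e_t=u_i(\varphi_i^t,0_{-i})$ if $i$ is the speaker. If $j\ne i$ is the speaker, set
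$$e_t=2\big(1-\varphi_i^t(0)\big)+\tfrac12u_i(0,\dots,0)+\tfrac12u_i(1_j,0_{-j}).$$
A listener gains at most $2$ by not playing $0$. Hence $\mathbb E[u_i(a^t)-e_t]\le0$ for every strategy of $i$, with equality if she conforms.

At the end of the epoch, $c(i)$ computes
$$\Theta_i=\hat F(\mathbf m')-Nx_i-\sum_{t=NL+1}^S\delta^{t-1}e_t+(v_i+\varepsilon x_i)\Big(\sum_{t=1}^S\delta^{t-1}-NL\Big).$$
Apply (B1) to each block, conditionally on the past. For every strategy of $i$ we get
$$\mathbb E\Big[\sum_{t=1}^S\delta^{t-1}u_i(a^t)+\Theta_i\Big]\le\mathbb E[v_i+\varepsilon x_i]\sum_{t=1}^S\delta^{t-1},\tag{1}$$
with equality if she conforms. Moreover $x_i\Theta_i\le2-N+O(\log^2N)\le0$, and $\Theta_i$ stays bounded as $\delta\to1$.

*The next state.* For $\delta$ close to $1$, the number $x_i+(1-\delta)\delta^{-S}\Theta_i/\varepsilon$ therefore lies in $[-1,1]$. The controller draws the next sign $x_i'$ with this mean. Then (1) becomes
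$$\mathbb E\Big[(1-\delta)\sum_{t=1}^S\delta^{t-1}u_i(a^t)+\delta^S(v_i+\varepsilon x_i')\Big]\le\mathbb E[v_i+\varepsilon x_i].$$
The first sign is drawn with mean $(w_i-v_i)/\varepsilon$. Telescoping over epochs shows that $i$ obtains at most $w_i$, and exactly $w_i$ if she conforms. ∎

## 4. The block protocol

We fix $v$ in the interior of $V^*$, and $\varepsilon>0$ such that $v+[-5\varepsilon,5\varepsilon]^I\subseteq V^*$. In particular $\varepsilon\le1/5$. This section defines the profiles $\sigma^x$ and analyses them against one arbitrary player.

### 4.1. Parameters

For each state $x$, choose a periodic sequence $a^1(x),a^2(x),\dots$ of pure profiles whose average payoff is within $\varepsilon$ of $v+5\varepsilon x$ in each coordinate. There is then a constant $C_0\geq 0$ such that
$$x_i\sum_{r'=1}^r\big(u_i(a^{r'}(x))-v_i\big)\ge4\varepsilon r-C_0\qquad\text{for all }i,x,r.\tag{2}$$
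For each $k$, choose a mixed profile $\alpha^k\in\prod_j\Delta(A_j)$ with rational probabilities such that
$$\max_{a_k}u_k(a_k,\alpha^k_{-k})\le v_k-4\varepsilon.\tag{3}$$
Let $D_i=A_i\cup\{\alpha_i^k\mid k\in I\}\subseteq\Delta(A_i)$. Its elements are the *legal* frequencies of $i$.

Fix $\tau>0$ such that $8\Phi\tau\le\varepsilon$ and distinct elements of each $D_i$ are more than $4\tau$ apart. Fix an integer $R\ge2(C_0+\Phi+1)/\varepsilon$.

A block consists of $R$ *long* slots of length $T=\lambda K$, and of some number $H$ of *short* slots of length $K$. The protocol also uses a probability $\xi\in(0,1/2]$. The number $H$ does not depend on $\lambda$, $\xi$ or $K$. The integer $\lambda$ and the probability $\xi$ are fixed in Section 5. We set $L=RT+HK$ and $\Lambda=(\Phi+1)T$.

The integer $K$ is chosen last, as a large multiple of all denominators occurring in the sets $D_i$. From now on, asymptotic notation refers to $K\to\infty$, and *negligible* means exponentially small in $K$.

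### 4.2. Construction of the protocol

At the start of each slot, each player selects a legal frequency. She *plays* it by drawing uniformly a sequence of actions with exactly that frequency.

**Messages.** To send a bit $b$, a player plays $b$ throughout a short slot, while the others play $0$. An observer reads $1$ if, and only if, the coordinate $1$ of her estimate exceeds $1/2$. Other messages use fixed-length binary codes, and an invalid word is read as a default message. A message is *relayed* along a path when each vertex sends what she has read to the next one. All paths and schedules are fixed in advance.

**The agreement routine.** Each player $j$ holds a bit $b_j$, initially her input. There is one phase for each player $k$, designed to succeed if $k$ is the deviator.

1. Player $k$ sends $b_k$ in one slot. Each observer of $k$ assigns it a *grade*. The grade is $0$ if the coordinate $1$ of her estimate is below $1/4$, it is $1$ if that coordinate is above $3/4$, and it is "?" otherwise.
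2. Player $c(k)$ also reads this slot in the ordinary way, obtaining a bit $b^*$. She relays $b^*$ to every $j\ne k$ along a path of $G-k$.
3. For each ordered pair $(m,j)$ of distinct players other than $k$, take the two paths of Lemma 3.1. The second vertex of the path from $k$ relays her grade to $j$ along the rest of that path. Player $m$ relays $b_m$ along the other path.
4. Each $j\ne k$ replaces every "?" that she received with her copy of $b^*$. She flips $b_j$ if, for some $m$, both values received for $(m,j)$ equal $1-b_j$.

The outputs are the bits held after the last phase.

**The opening.** For each $k$, player $c(k)$ relays $x_k$ to every $j\ne k$ along a path of $G-k$. The players then run the agreement routine on these values, with $k$ using the input $+1$. Each player $j$ thereby obtains a state $x^j$.

**The rounds.** The opening is followed by rounds $r=1,\dots,R$. At the start of round $r$, player $j$ forms a *plan* $o^j\in\prod_kD_k$. If she has previously convicted a player $k$ with $x^j_k=-1$, her plan is $\alpha^k$ for the first such $k$. Otherwise it is $a^r(x^j)$. The round has four steps.

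1. *Pledge.* In one short slot, each $j$ plays $o_j^j$, called her *pledge*. The protocol never uses the signals of this slot.
2. *Instructions.* For each $j$, each instructor $k$ of $j$ sends her an element of $D_j$. With probability $1-\xi$ it is the *intended* element $o^k_j$. Otherwise it is uniform among the other elements. The sender makes no further use of it, and nobody but $j$ uses the signals of these slots.
3. *Action.* In one long slot, each $j$ plays the frequency given by the decision rule below.
4. *Accusation.* An observer $j$ of $k$ *raises an alarm* about $k$ if $\|\hat p_{kj}-o_k^j\|>\tau$ in the long slot. For all distinct $k,m,j$, take a path from $k$ to $j$ in $G-m$. Its second vertex relays to $j$, along that path, whether she raised an alarm about $k$. Player $j$ votes against $k$ if an alarm arrives for every $m\notin\{k,j\}$. Nobody votes against herself. For each $k$, the agreement routine is run on these votes, and a player *convicts* $k$ if her output is a vote against $k$.

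**The decision rule.** Let $\mathbf y$ and $\mathbf y'$ be the signal sequences that $j$ received about her two instructors while they instructed her. Let $P(\mathbf y\mid\iota)$ and $P'(\mathbf y'\mid\iota')$ be their probabilities given instructions $\iota,\iota'\in D_j$. Let $\psi_j(p,\iota)$ be the probability that $\|\hat p_{j\,c(j)}-\iota\|>\tau$ in a long slot where $j$ has frequency $p$. With pledge $o$, player $j$ plays the first $d\in D_j$, in some fixed order, that minimises
$$\kappa_j(o,d;\mathbf y,\mathbf y')=\sum_{\iota,\iota'\in D_j}P(\mathbf y\mid\iota)\,P'(\mathbf y'\mid\iota')\Big(\Lambda\,\mathbf 1[\iota=\iota']\,\psi_j(d,\iota)+K^{-3}\,\mathbf 1[d\ne o]\Big).$$
Intuitively, she obeys her instructors when they agree, and keeps to her pledge when they do not. We set
$$\theta_j(o)=\sum_{\mathbf y,\mathbf y'}\min_{d\in D_j}\kappa_j(o,d;\mathbf y,\mathbf y').$$

This completes the definition of $\sigma^x$.

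### 4.3. Correctness of the protocol

An instruction $\iota$, received as $\mathbf y$, is *clear* if $P(\mathbf y\mid\iota)\ge(1-K^{-5})\sum_{\iota''}P(\mathbf y\mid\iota'')$. The same definition applies to the second instructor.

**Lemma 4.1.** *For large $K$:*

1. *every instruction is clear except with negligible probability;*
2. *if one of the two instructions sent to $j$ is clear and equals her pledge $o$, then the decision rule selects $o$;*
3. *$0\le\theta_j(o)=O(K^{-3})$.*

*Proof.* (1) The probability of misreading an instruction is negligible. If $\iota$ is not clear, then $P(\mathbf y\mid\iota)\le K^5\sum_{\iota''\ne\iota}P(\mathbf y\mid\iota'')$. Sum this over the unclear sequences $\mathbf y$ that are read as $\iota$. The right-hand side is at most $K^5$ times a sum of probabilities of misreading.

(2) Divide $\kappa_j$ by $\sum_{\iota,\iota'}P(\mathbf y\mid\iota)P'(\mathbf y'\mid\iota')$. For $d=o$, the quotient is at most $\Lambda(\psi_j(o,o)+K^{-5})=O(K^{-4})$. For $d\ne o$, it is at least $K^{-3}$.

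(3) Bound the minimum by taking for $d$ the instruction read from $\mathbf y$. The terms containing $\Lambda$ then have a negligible sum, and the others sum to at most $|D_j|^2K^{-3}$. ∎

From now on we fix a player $i$ who plays arbitrarily, while the others follow $\sigma^x_{-i}$. Within a slot, no action depends on the signals about $i$ produced in that slot. Lemma 3.2 therefore applies to $i$ conditionally on the actions played, even if she adapts to what she sees.

For $k\ne i$ and $t\in z$, let $\bar p_k^t$ be the frequency of $k$ from period $t$ to the end of the slot $z$. An *accident* is any of the following events.

- **(A1)** In a given slot, $\|\hat p_{kj}-p_k\|>\tau$ for a given arc $k\to j$ with $k,j\ne i$.
- **(A2)** In a given slot $z$, $\sum_{t\in z}\|\bar p^t_k-p_k\|>\tau|z|/n$ for a given $k\ne i$.
- **(A3)** A given instruction sent by some $k\ne i$ is not the intended one.
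- **(A4)** A given instruction from $k\ne i$ to $j\ne i$ is not clear.

The number of these events is bounded by a constant $H'$, independent of $\lambda$, $\xi$ and $K$.

A slot is *blurred* if no $p\in\Delta(A_i)$ is within $\tau$ of the estimates of all the observers of $i$. By Lemma 3.2, the probability of this is a function $\beta_z(p_i)$ of the frequency of $i$, and it is uniformly negligible. A run is *calm* if it has no accident and no blurred slot.

**Lemma 4.2.** *For large $K$, each accident $E$ has an associated function $\eta_E\in[0,\xi]$ of the records of the players other than $i$, such that $\mathbb E[\mathbf 1_E-\eta_E]=0$ for every strategy of $i$.*

*Proof.* For (A1) and (A2), take the probability of $E$ given $p_k$. For (A3), take $\xi$. For (A4), take the probability of $E$ given the instruction sent. None of these conditional probabilities depends on the strategy of $i$.

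They are negligible for (A1) and (A4). For (A2), $\bar p_k^t$ is the empirical distribution of a sample drawn without replacement. If $s$ periods remain, its expected distance to $p_k$ is $O(s^{-1/2})$. The sum thus has expectation $O(\sqrt K)$, and Markov's inequality gives $\eta_E=O(K^{-1/2})$. ∎

The rest of the analysis is deterministic. In a calm run, messages between players other than $i$ are read and graded correctly.

**Lemma 4.3.** *In a calm run, each execution of the agreement routine gives the same output to all players other than $i$. If their inputs are all equal, the output is that input.*

*Proof.* Suppose that all players other than $i$ hold $b$ at the start of a phase. For $j\ne i$ and any $m$, one of the two paths for $(m,j)$ avoids $i$ entirely, and so delivers $b$. Hence $j$ does not flip her bit, and unanimity is preserved.

It remains to show that phase $k=i$ creates unanimity. All relaying in that phase is done by players other than $i$. The estimates of the observers of $i$ are within $2\tau\le1/4$ of that of $c(i)$, so each grade is $b^*$ or "?". After replacement, every path from $i$ delivers $b^*$. If some $m\ne i$ holds $b^*$, then all players other than $i$ end with $b^*$. Otherwise they were already unanimous. ∎

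Write $\hat p_r$ for the estimate $\hat p_{i\,c(i)}$ in the long slot of round $r$.

**Proposition 4.4.** *In a calm run, the players other than $i$ obtain the same state $\tilde x$, and $\tilde x_i=x_i$. In each round $r$ they have the same plan $o(r)$, they play it in the long slot, and both instructions to $i$ equal $o_i(r)$. Moreover:*

1. *if $x_i=+1$, then $o(r)=a^r(\tilde x)$ for all $r$;*
2. *if $x_i=-1$, there is $r_0\in\{1,\dots,R\}$ such that $o(r)=a^r(\tilde x)$ for $r\le r_0$, $o(r)=\alpha^i$ for $r>r_0$, and $\|\hat p_r-o_i(r)\|\le3\tau$ for $r<r_0$.*

*Proof.* The sign $x_i$ is relayed within $G-i$, so the first claim follows from Lemma 4.3. By the same lemma, the players other than $i$ agree on all convictions, hence on all plans. Their instructions are the intended ones. Each $j\ne i$ has an instructor other than $i$, whose instruction is clear and equals her pledge. By Lemma 4.1, she plays $o_j(r)$.

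Let $k\ne i$. Since $k$ plays the plan, no player other than $i$ raises an alarm about her. Each $j\notin\{i,k\}$ receives no alarm along the path that avoids $i$, and does not vote against $k$. By Lemma 4.3, $k$ is never convicted. This proves the first item.

For the second, let $r_0$ be the first round in which $i$ is convicted, or $R$ if there is none. If $\|\hat p_r-o_i(r)\|>3\tau$, then every observer of $i$ raises an alarm, since the slot is not blurred. These alarms are relayed within $G-i$. All other players vote against $i$, so she is convicted and $r\ge r_0$. ∎

## 5. 2-connected monitoring graphs

We now add transfers to the protocol, and prove the following result.

**Theorem 5.1.** *For every game with private signals whose monitoring graph is 2-connected, the folk theorem holds.*

### 5.1. Construction of the transfers

Fix $\lambda$ and $\xi$ such that
$$(\Phi+2)H\le\varepsilon R\lambda,\qquad(\Phi+2)H'\xi\le\varepsilon/2,\tag{4}$$
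and set $\Gamma=(\Phi+2)L$. For player $i$ and $d\in D_i$, consider the polynomials
$$Q(p)=\prod_{d'\in D_i}\|p-d'\|_2^2,\qquad M_d(p)=\prod_{d'\in D_i\setminus\{d\}}\frac{\|p-d'\|_2^2}{\|d-d'\|_2^2}.$$
On $D_i$, the polynomial $Q$ vanishes and $M_d$ is the indicator of $d$. Let $\hat Q^z$ and $\hat M^z_d$ be their estimators in slot $z$, given by Lemma 3.2. For each slot, define
$$U_z=\sum_{t\in z}u_i(\varphi_i^t,\bar p^t_{-i}),\qquad X_z=\hat Q^z+x_i\Gamma\Big(\mathbf 1[z\text{ is blurred}]-\sum_{d\in D_i}\beta_z(d)\hat M_d^z\Big).$$

Now consider round $r$, with pledge slot $z$ and long slot $z'$. Let $\iota,\iota'$ be the instructions sent to $i$, and let $\mu,\mu'$ be the distributions from which they were drawn. Set
$$\omega_r=\frac1{\mu(\iota)\mu'(\iota')},\qquad\text{so that}\qquad 1\le\omega_r\le(|D_i|/\xi)^2=O(1).$$
The charge for disobeying, and its corrected version, are
$$B_r=\omega_r\,\Lambda\,\mathbf 1[\iota=\iota']\,\mathbf 1\big[\|\hat p_r-\iota\|>\tau\big],$$
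$$Z_r=B_r+\omega_rK^{-3}\Big(1-\sum_d\hat M^z_d\hat M_d^{z'}\Big)-\sum_d\theta_i(d)\hat M_d^z.$$
The transfer is
$$\pi_i=L(v_i+\varepsilon x_i)-\sum_z(U_z+X_z)-x_i\Gamma\sum_E(\mathbf 1_E-\eta_E)-\mathbf 1[x_i=+1]\sum_rZ_r,\tag{5}$$
where $z$ ranges over all slots and $E$ over all accidents. Every term is a function of the records of the players other than $i$. We use (5) on the records that can occur when these players follow the protocol, and set $\pi_i=-x_i$ on all other records.

### 5.2. Optimality of the protocol

The next lemma is where the weights $\omega_r$ remove the dependence on the past.

**Lemma 5.2.** *Let $J_r$ be the event that the frequency of $i$ is illegal in the pledge slot or in the long slot of round $r$. There is a constant $C$, independent of $K$, such that every strategy of $i$ satisfies $\mathbb EZ_r\ge-CK^{-3}\,\mathbb P(J_r)$. Under $\sigma_i^x$, we have $\mathbb EZ_r=0$.*

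*Proof.* Let $p$ and $p'$ be the frequencies of $i$ in the two slots. The signals about $i$ in these slots influence no action until the long slot has ended. Averaging over them gives
$$\mathbb EZ_r=\mathbb E\Big[\omega_r\,\gamma(p,p';\iota,\iota')-\sum_d\theta_i(d)M_d(p)\Big],$$
where
$$\gamma(p,p';\iota,\iota')=\Lambda\,\mathbf 1[\iota=\iota']\,\psi_i(p',\iota)+K^{-3}\Big(1-\sum_dM_d(p)M_d(p')\Big).$$

Let $o$ and $d$ be legal frequencies nearest to $p$ and $p'$, respectively. If $\iota=d$, then $\psi_i(d,\iota)$ is negligible. If $\iota\ne d$, then $\|p'-\iota\|>2\tau$, so $1-\psi_i(p',\iota)$ is negligible. In both cases $\psi_i(p',\iota)\ge\psi_i(d,\iota)$ up to a negligible error. The polynomial terms are $O(K^{-3})$, by Lemma 4.1. Outside $J_r$ we have $(p,p')=(o,d)$. Therefore
$$\mathbb EZ_r\ge\mathbb E\big[\omega_r\,\gamma(o,d;\iota,\iota')-\theta_i(o)\big]-CK^{-3}\,\mathbb P(J_r),\tag{6}$$
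with equality if $\mathbb P(J_r)=0$.

Now condition on the run up to the end of the pledge slot. This fixes $o$, $\mu$ and $\mu'$. Player $i$ learns about $(\iota,\iota')$ only through her signals $(\mathbf y,\mathbf y')$. No other player makes further use of these instructions or of the signals they produce. Hence $d$ is a function of $(\mathbf y,\mathbf y')$ and of randomness independent of $(\iota,\iota',\mathbf y,\mathbf y')$. For some transition probability $\chi$, the joint law is thus
$$\mu(\iota)\,\mu'(\iota')\,P(\mathbf y\mid\iota)\,P'(\mathbf y'\mid\iota')\,\chi(d\mid\mathbf y,\mathbf y').$$
The weight $\omega_r$ cancels the first two factors. The conditional expectation of $\omega_r\gamma(o,d;\iota,\iota')$ is therefore
$$\sum_{\mathbf y,\mathbf y'}\sum_{d}\chi(d\mid\mathbf y,\mathbf y')\,\kappa_i(o,d;\mathbf y,\mathbf y')\ \ge\ \theta_i(o),$$
with equality when $i$ uses the decision rule. Together with (6), this proves both claims. ∎

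**Lemma 5.3.** *Condition (B1) holds for large $K$.*

*Proof.* Consider a period $t$. Condition on the past and on the frequencies chosen by the other players for the current slot. Their actions at $t$ are then independent of each other and of $a_i^t$, with laws $\bar p_k^t$. Since $\varphi_i^t$ is unbiased, we get $\mathbb E\sum_zU_z=\mathbb E\sum_tu_i(a^t)$. By Lemma 4.2, the accident terms in (5) have mean zero. Thus
$$\mathbb E\Big[\sum_tu_i(a^t)+\pi_i\Big]=L(v_i+\varepsilon x_i)-\sum_z\mathbb EX_z-\mathbf 1[x_i=+1]\sum_r\mathbb EZ_r.\tag{7}$$

Given the frequency $p$ of $i$ in $z$, the mean of $X_z$ is
$$Q(p)+x_i\Gamma\Big(\beta_z(p)-\sum_d\beta_z(d)M_d(p)\Big).$$
This is zero if $p$ is legal. If $p$ is illegal, its Euclidean distance to the nearest legal frequency is at least $1/T$. Its distances to the other legal frequencies are bounded below by a positive constant. The term containing $\Gamma$ is negligible. So the mean is at least $c_0K^{-2}$, for some constant $c_0>0$.

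Each slot with an illegal frequency thus costs $i$ at least $c_0K^{-2}$ in expectation. By Lemma 5.2, it gains her at most $CK^{-3}$. For large $K$, the right-hand side of (7) is therefore at most $L(v_i+\varepsilon x_i)$. Under $\sigma_i^x$ all frequencies are legal and $\mathbb EZ_r=0$, so equality holds. ∎

### 5.3. Sign of the transfers

**Lemma 5.4.** *Condition (B2) holds for large $K$.*

*Proof.* We only need to consider records on which (5) is used. The terms $\hat Q^z$, $\Gamma\beta_z(d)\hat M_d^z$ and $Z_r-B_r$ are $O(1)$, and their number does not depend on $K$. By (4), we have $\Gamma\sum_E\eta_E\le\varepsilon L/2$. Also $|U_z|\le\Phi|z|$, $B_r\ge0$ and $|v_i+\varepsilon x_i|\le1$.

If the run is not calm, at least one indicator contributes $-\Gamma$ to $x_i\pi_i$. Hence
$$x_i\pi_i\le L+\Phi L+\varepsilon L/2-\Gamma+O(1)\le-L/2+O(1)\le-1.$$

Assume now that the run is calm, so that Proposition 4.4 applies. Write $U_r$ for the term $U_z$ of the long slot of round $r$. Since (A2) does not occur, multilinearity gives
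$$\big|U_r-T\,u_i(\hat p_r,o_{-i}(r))\big|\le\Phi\tau T.\tag{8}$$
Let $Y=\sum_r\big(U_r+\mathbf 1[x_i=+1]B_r\big)$. We claim that
$$x_i(Y-RTv_i)\ge3\varepsilon RT.\tag{9}$$

*Case $x_i=+1$.* If $\|\hat p_r-o_i(r)\|\le\tau$, then (8) gives $U_r\ge T(u_i(o(r))-2\Phi\tau)$. Otherwise $B_r\ge\Lambda$, so $U_r+B_r\ge T\ge Tu_i(o(r))$. By (2),
$$Y\ge T\big(R(v_i+4\varepsilon)-C_0-2\Phi\tau R\big).$$

*Case $x_i=-1$.* For $r<r_0$, (8) gives $U_r\le T(u_i(o(r))+4\Phi\tau)$. For $r=r_0$, we have $U_r\le\Phi T\le T(u_i(o(r))+\Phi+1)$. For $r>r_0$, the estimate $\hat p_r$ is within $\tau$ of $\Delta(A_i)$, so (3) and (8) give $U_r\le T(v_i-4\varepsilon+2\Phi\tau)$. By (2),
$$Y\le T\big(R(v_i-4\varepsilon)+C_0+\Phi+1+4\Phi\tau R\big).$$

In both cases, (9) follows from the choice of $\tau$ and $R$. Adding the short slots, and using $L=RT+HK$ and (4), we obtain
$$x_i\pi_i\le-3\varepsilon RT+(\Phi+1)HK+\tfrac32\varepsilon L+O(1)\le-\tfrac12\varepsilon RT+O(1)\le-1.$$
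∎

*Proof of Theorem 5.1.* By Lemmas 5.3 and 5.4, each $v$ in the interior of $V^*$ has a block scheme for some $\varepsilon>0$. By Proposition 3.4 and Lemma 2.2, a whole neighbourhood of $v$ consists of sequential-equilibrium payoffs for all $\delta$ close enough to $1$. Any compact subset of the interior is covered by finitely many such neighbourhoods. ∎

## 6. Networks that are not 2-connected

A *noisy network* is a monitoring structure in which $G$ is symmetric, all signals $y_{kj}$ are independent given the actions, and $Y_{kj}$ is a singleton unless $k\to j$ is an arc.

**Theorem 6.1.** *Consider a noisy network that is not 2-connected. There are payoff functions for which a non-empty open subset of $\mathbb R^I$ is contained in $V^*$ but contains no Nash-equilibrium payoff, for any $\delta$. If $G$ is connected, each payoff can be made to depend only on the actions of the player herself and of one neighbour.*

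*Proof.* Take $m$ such that $G-m$ is disconnected, and take $j$ and $k$ in different components of $G-m$. Choose a map $f\colon I\to I$ without fixed points such that $f(k)=m$ and $f(m)=j$. If $G$ is connected, choose $j$, $k$ and $f$ so that every $i$ is adjacent to $f(i)$. Let
$$u_i(a)=\mathbf 1[a_i=1]+2\cdot\mathbf 1[a_{f(i)}=1].$$
All minmax values equal $1$. The feasible set is the image of $[0,1]^I$ under the linear map $b\mapsto(b_i+2b_{f(i)})_i$. This map is invertible, since a vector in its kernel vanishes on the cycles of $f$, and hence everywhere.

Take $b_k=0.5$ and $b_i=0.9$ for $i\ne k$. The image of $b$ lies in the interior of $V^*$, with $v_k=2.3$ and $v_m=2.7$. It thus suffices to prove that every Nash equilibrium $\sigma$ has a payoff $v$ satisfying
$$v_k\ge2v_m-3.\tag{10}$$

Let $I_0$ be the component of $j$ in $G-m$. The *local history* of $m$ consists of her own actions and her signals about $I_0$. Suppose that the players of $I_0$ follow $\sigma$, and that the others play arbitrarily. The probability of a finite joint history is a product of two factors. One involves only the histories of $I_0$ and the local history of $m$. The other does not involve the histories of $I_0$. So, given everything observed outside $I_0$, the law of the histories of $I_0$ depends only on the local history of $m$.

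Since $u_m$ depends only on $a_m$ and $a_j$, player $m$ faces a discounted Markov decision problem whose states are her local histories. Let $V$ be its optimal value, and let $\rho(h,a)\ge0$ be the loss from choosing $a$ at $h$ and playing optimally afterwards. Whatever the players outside $I_0$ do, the payoff of $m$ equals
$$V-\mathbb E\sum_{t\ge1}\delta^{t-1}\rho(h^t,a^t_m).$$
As $\sigma$ is an equilibrium, $v_m=V$ and all these losses vanish almost surely under $\sigma$.

Now let $k$ deviate by always playing $1$. By full support, every finite private history of $m$ that can now occur could also occur under $\sigma$. The losses therefore still vanish, and $m$ still receives $v_m$. The expected discounted frequency with which $m$ plays $1$ is then at least $v_m-2$. So the deviation gives $k$ at least $1+2(v_m-2)$, which proves (10). ∎

**Corollary 6.2.** *On a noisy network, the folk theorem holds for all payoff functions if, and only if, the network is 2-connected.*

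## 7. Conclusion

**Summary of the results.** Noise on the links of a 2-connected graph does not prevent the folk theorem, however strong it is, provided that the links identify actions. Neither communication nor public randomisation is needed. On undirected networks with independent links, the validity of the folk theorem for all payoffs depends on the graph alone.

**Discussion of the hypotheses.** We assumed that a player learns nothing about the noise in the signals that concern her. This lets us apply Lemma 3.2 to a deviator, and our proof does not cover arbitrary correlation between signals. Full support is used in Lemma 2.2 and in Theorem 6.1, so our statements do not include noiseless links. The protocol needs three players, and we make no claim about the boundary of $V^*$. For directed graphs, we have only shown that 2-connectivity is sufficient.
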